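\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}
{\catcode`@=11\global\let\c@equation=\c@theorem}
\renewcommand{\theequation}{\thetheorem}

\newcommand{\IN}{{\mathbb N}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Prob}{\operatorname{Prob}}
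\newcommand{\sd}{\operatorname{sd}}
\newcommand{\vol}{\operatorname{vol}}

\title{Simplicial volume and the dimension of quotient groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed aspherical manifold has simplicial volume zero if its
fundamental group has a non-trivial elementary amenable normal subgroup, for
instance a non-trivial center. This settles the elementary amenable case of a
question of L\"uck. The underlying result is that a group acting freely and
cocompactly on a connected $CW$-complex with finite-dimensional rational
homology has finite rational cohomological dimension. It also shows that the
rational cohomological dimension is additive in every extension of groups whose
kernel and middle term are of type FP.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about the simplicial volume of closed aspherical manifolds and
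about the cohomological dimension of groups of deck transformations. The two
topics are linked by the following situation.

\begin{setup}\label{set:covering}
Let $X$ be a connected finite $CW$-complex and let $\overline{X}\to X$ be a
regular covering with group of deck transformations $Q$. Suppose that
$\overline{X}$ is connected and that $H_*(\overline{X};\IQ)$ is
finite-dimensional. Denote by $r$ the largest integer with
$H_r(\overline{X};\IQ)\neq 0$.
\end{setup}

The motivating example is a closed aspherical manifold $M$ whose fundamental
group $G$ has a non-trivial abelian normal subgroup $A$, with the covering
$A\backslash\widetilde{M}\to M$ and $Q=G/A$. Many invariants of such a manifold
are known to vanish: the $L^2$-Betti numbers~\cite{CG}, the
$L^2$-torsion~\cite{Weg}, and the growth of the homology and of its torsion in
towers of finite coverings~\cite[Corollary~1.13]{Lue13}. L\"uck has asked whether
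a non-trivial amenable normal subgroup also forces the simplicial volume $\|M\|$
to vanish, see~\cite[Chapter~14]{Lue02} and the discussion in~\cite{LMR}.

To our knowledge this has been open even when $G$ has non-trivial center. One has
$\|M\|=0$ if $M$ carries a non-trivial smooth $S^1$-action~\cite{Gro,Yan}, but
the center need not come from such an action~\cite{CWY}. One also has $\|M\|=0$
by a standard argument if $G/A$ is \emph{assumed} to have finite rational
cohomological dimension. We prove that this assumption is always satisfied
(Theorem~\ref{the:main}), and thereby answer the question for all elementary
amenable normal subgroups (Corollary~\ref{cor:aspherical}). For arbitrary
amenable normal subgroups it remains open, see Question~\ref{que:amenable}.
Consequences for extensions of groups are given in
Subsection~\ref{subsec:groups}.

The reduction to an abelian normal subgroup follows~\cite{Lue13}, and one step of
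the proof has a parallel in~\cite[Subsections~3.3 and~3.7]{Lue13}. There
one descends from $G$ to $Q=G/A$ without assuming anything about $Q$, and uses
that the homology of $A$ is small in order to carry an estimate, degree by
degree, between the two levels. The quantity estimated there is the number of
generators of homology groups. We estimate word lengths instead, and find that
the homology of $Q$ in degree $m$ is carried by simplices whose length is linear
in $m$. A probabilistic argument then shows that such simplices carry no homology
when $m$ is large. The sources of that argument are listed in
Remark~\ref{rem:credits}.

\section{Statement of results}

\subsection{Main result}

We write $\cd_k(Q)$ for the cohomological dimension of a group $Q$ over a field
$k$. We have $\cd_{\IQ}(Q)=\cd_{\IR}(Q)$, because every $\IQ Q$-module $V$ is a
direct summand of $\IR\otimes_{\IQ}V$. The \emph{$\ell^1$-seminorm} of a real
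homology class is the infimum of the $\ell^1$-norms of the singular cycles
representing it. The \emph{simplicial volume} $\|M\|$ of a closed connected
oriented manifold is the $\ell^1$-seminorm of its fundamental class.

\begin{theorem}[Coverings with finite-dimensional homology]\label{the:main}
Consider Setup~\ref{set:covering}. Let $n$ be an integer such that $H^j(X;W)=0$
for all $j>n$ and all local coefficient systems $W$, for instance $n=\dim(X)$.
Then:
\begin{enumerate}
\item\label{the:main:cd} We have $\cd_{\IQ}(Q)\le n-r$;
\item\label{the:main:norm} If $\pi_1(\overline{X})$ is amenable, the
$\ell^1$-seminorm vanishes on $H_j(X;\IR)$ for all $j>n-r$.
\end{enumerate}
\end{theorem}

\begin{remark}
The content of assertion~\eqref{the:main:cd} is that $\cd_{\IQ}(Q)$ is finite.
The value of the bound then comes from a spectral sequence. No hypothesis such as
residual finiteness, virtual torsionfreeness or finite asymptotic dimension is
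imposed on $Q$ or on $\pi_1(X)$.

The assertion is false for $\cd_{\IZ}$, as the antipodal action of $\IZ/2$ on a
sphere shows. It is also false without the condition on $H_*(\overline{X};\IQ)$,
since every finitely generated group acts freely and cocompactly on a connected
graph.
\end{remark}

\subsection{Simplicial volume}

\begin{corollary}[Closed manifolds]\label{cor:manifolds}
Let $M$ be a closed connected oriented topological manifold of dimension $n$.
Let $N\subseteq\pi_1(M)$ be a normal subgroup such that the reduced rational
homology of $N\backslash\widetilde{M}$ is finite-dimensional and non-zero. Then
the fundamental class of $M$ maps to zero in $H_n(\pi_1(M)/N;\IQ)$. If $N$ is
amenable, then $\|M\|=0$.
\end{corollary}
\begin{proof}
The manifold $M$ is homotopy equivalent to a finite $CW$-complex~\cite{Wes}, and
its cohomology with local coefficients vanishes above degree $n$. Hence
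Theorem~\ref{the:main} applies with $r\ge1$.
\end{proof}

\begin{corollary}[Aspherical closed manifolds]\label{cor:aspherical}
Let $M$ be a closed connected oriented aspherical topological manifold. If
$\pi_1(M)$ has a non-trivial elementary amenable normal subgroup, then
\[
\|M\|=0.
\]
In particular this holds if the center of $\pi_1(M)$ is non-trivial.
\end{corollary}
\begin{proof}
The group $\pi_1(M)$ is torsionfree and has cohomological dimension $\dim(M)$. A
group of finite cohomological dimension with a non-trivial elementary amenable
normal subgroup has a non-trivial abelian normal subgroup $A$,
see~\cite[Corollary~2]{HL}. The rank of $A$ is at least $1$ and at most
$\dim(M)$. The space $A\backslash\widetilde{M}$ is a model for $BA$, so its
rational homology is the exterior algebra on $\IQ\otimes_{\IZ}A$,
see~\cite[Theorem~V.6.4]{Bro}. This holds whether or not $A$ is finitely
generated. Now Corollary~\ref{cor:manifolds} applies with $N=A$.
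\end{proof}

\subsection{Extensions of groups}\label{subsec:groups}

A group $G$ is \emph{of type FP over $\IQ$} if the trivial $\IQ G$-module $\IQ$
has a resolution of finite length by finitely generated projective modules.

\begin{theorem}[Dimension of quotient groups]\label{the:groups}
Let $1\to N\to G\to Q\to1$ be an extension of groups, where $G$ is of type FP
over $\IQ$.
\begin{enumerate}
\item\label{the:groups:ineq} If $H_*(N;\IQ)$ is finite-dimensional with top
degree $r$, then
\[
\cd_{\IQ}(Q)\le\cd_{\IQ}(G)-r;
\]
\item\label{the:groups:eq} If $N$ is of type FP over $\IQ$, then
\[
\cd_{\IQ}(G)=\cd_{\IQ}(N)+\cd_{\IQ}(Q).
\]
\end{enumerate}
\end{theorem}

The equality in assertion~\eqref{the:groups:eq} is due to Fel'dman under the
additional hypothesis $\cd_{\IQ}(Q)<\infty$, see~\cite[Theorem~5.5]{Bie}. What we
add is that this hypothesis is automatic.

\begin{example}[Burghelea's Conjecture]
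Let $g$ be an element of infinite order in a group $G$, with centralizer $C(g)$.
Burghelea~\cite{Bur} conjectured that the inverse limit of the groups
$H_{*+2k}(C(g)/\langle g\rangle;\IQ)$ under the Gysin maps vanishes if $G$ has a
finite classifying space; see~\cite{EM} for a survey. Theorem~\ref{the:groups}
proves this vanishing whenever $C(g)$ is of type FP over $\IQ$. In particular the
conjecture holds for central elements.
\end{example}

\begin{example}[Actions on $S^k\times\IR^l$]
Suppose that a discrete group $Q$ acts freely, properly and cocompactly on
$S^k\times\IR^l$, where $k\ge1$. Then $\cd_{\IQ}(Q)\le l$ by
Theorem~\ref{the:main}.
\end{example}

\begin{question}\label{que:amenable}
Does Corollary~\ref{cor:aspherical} hold for every non-trivial amenable normal
subgroup $N\subseteq\pi_1(M)$?
\end{question}

The answer is yes if the reduced rational homology of $N$ is finite-dimensional
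and non-zero, by Corollary~\ref{cor:manifolds}. It is also yes if $N$ is of type
FP over $\IQ$: then $N$ is infinite,
Theorem~\ref{the:groups}~\eqref{the:groups:eq} gives
$\cd_{\IQ}(\pi_1(M)/N)<\dim(M)$, and one concludes as in
Subsection~\ref{subsec:finish}.

\section{Preliminaries}

Chain complexes are concentrated in non-negative degrees. Unadorned tensor
products are taken over $\IR$ and carry the diagonal action.

\begin{notation}
For a finitely generated group $Q$ we fix a finite symmetric generating set
containing $1$, and an integer $s\ge2$ which is at least its cardinality. Let
$|g|$ be the word length and $d(x,y)=|x^{-1}y|$ the word metric. A ball of
integer radius $R$ has at most $s^R$ elements.
\end{notation}

\subsection{Two resolutions}

Let $B_*$ be the homogeneous bar resolution of the trivial $\IR Q$-module $\IR$.
An $\IR$-basis of $B_m$ consists of the \emph{$m$-simplices}
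$\sigma=(x_0,\dots,x_m)\in Q^{m+1}$.

\begin{definition}[Short simplices]
The \emph{length} of $\sigma=(x_0,\dots,x_m)$ is $\sum_{i=1}^m d(x_{i-1},x_i)$.
Given an integer $a\ge1$, we call $\sigma$ \emph{$a$-short} if its length is at
most $am$.
\end{definition}

There are $\binom{am+m}{m}\le2^{(a+1)m}$ choices for the numbers
$d(x_{i-1},x_i)$ in an $a$-short $m$-simplex. Hence
\begin{equation}\label{eq:count}
\bigl|\{\text{$a$-short $m$-simplices with $x_0=1$}\}\bigr|\le(2^{a+1}s^a)^m.
\end{equation}

Let $\varepsilon\colon\IR Q\to\IR$ be the augmentation. Let $\Lambda_m$ be the
$(m+1)$th exterior power of the vector space $\IR Q$, with the differential
\[
\partial(v_0\wedge\dots\wedge v_m)=\sum_{i=0}^m(-1)^i\varepsilon(v_i)\cdot
v_0\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_m.
\]
This is the oriented chain complex of the full simplex on $Q$, so it is a
resolution of $\IR$. Antisymmetrization exhibits $\Lambda_m$ as a direct summand
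of $B_m$. Therefore $\Lambda_*$ is a projective $\IR Q$-resolution.

\subsection{An invariant form of the Local Lemma}

We use the following theorem of Moser and Tardos~\cite[Theorem~1.2]{MT}. Consider
finitely many independent random variables and finitely many events, each
determined by a specified set of these variables. Let $D\ge2$. Suppose that every
event has probability at most $1/(eD)$ and shares variables with at most $D$
events, itself included. Sample all variables, and then repeatedly pick an event
which currently holds and resample its variables. Then, however the events are
picked, the expected number of times that a given event is picked is at most
$1/(D-1)$.

A countable group $Q$ acts on $\Omega=[0,\infty)^Q$ by $(gE)_q=E_{g^{-1}q}$. The
next lemma is known in greater generality, see~\cite{Ber}. We include the short
deduction.

\begin{lemma}\label{lem:LLL}
Let $\IP$ be a product probability measure on $\Omega$ with identical factors.
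Let $Z\subseteq\Omega$ be a Borel set determined by the coordinates in a finite
set $T\subseteq Q$. Let $D\ge2$ be an integer such that $gT\cap T\ne\emptyset$
for at most $D$ elements $g\in Q$. If $e\cdot D\cdot\IP(Z)\le1$, then there is a
$Q$-invariant Borel probability measure $\nu$ on $\Omega$ with $\nu(Z)=0$.
\end{lemma}
\begin{proof}
Start with a sample of $\IP$ and modify it in rounds. In each round give all
$x\in Q$ new independent labels, uniformly distributed in $[0,1]$. Call $x$
\emph{selected} if the current configuration lies in $xZ$ and the label of $x$ is
smaller than that of every $y\neq x$ with $yT\cap xT\ne\emptyset$. Resample the
coordinates in $xT$ for all selected $x$. These sets $xT$ are pairwise disjoint.
The law of the whole process is $Q$-invariant.

Fix $x\in Q$ and $t\ge1$. The number of selections of $x$ in the first $t$ rounds
is unchanged if we allow only elements of a sufficiently large finite set to be
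selected. After this restriction the process is a run of the procedure of Moser
and Tardos, since the resamplings of one round can be done one after the other.
Letting $t$ tend to infinity, we see that the expected total number of selections
of $x$ is at most $1$. So almost surely every coordinate changes only finitely
often. Let $\nu$ be the law of the limit configuration. It is $Q$-invariant.

Let $p_t$ be the probability that the configuration lies in $Z$ at the beginning
of round $t$. The element $1$ is selected in this round with probability at least
$p_t/D$. Hence $\sum_tp_t\le D$. Almost surely the configuration therefore lies
in $Z$ in only finitely many rounds. Since it is eventually constant on $T$, we
get $\nu(Z)=0$.
\end{proof}

\subsection{Ties among random affine functions}

\begin{lemma}\label{lem:ties}
Let $\Delta\subseteq\IR^m$ be compact and let $(f_q)_{q\in T}$ be a finite family
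of affine functions on $\IR^m$. Suppose that for all $q_0,\dots,q_m\in T$
\[
\bigl|\det\bigl(\nabla f_{q_1}-\nabla f_{q_0},\dots,
\nabla f_{q_m}-\nabla f_{q_0}\bigr)\bigr|\le J.
\]
Let $(E_q)_{q\in T}$ be independent random variables with
$\IP(E_q>u)=e^{-\beta u}$ for $u\ge0$, where $\beta>0$, and put $g_q=E_q-f_q$.
Then the probability that for some $\tau\in\Delta$ the maximum of the numbers
$g_q(\tau)$ is attained by at least $m+1$ indices $q$ is at most
$\beta^m\cdot J\cdot\vol(\Delta)$.
\end{lemma}
\begin{proof}
For fixed $\tau$ let $u\mapsto\rho_q(\tau,u)$ be the density of the random
variable $g_q(\tau)$, and put $\pi_q(\tau,u)=\IP(g_q(\tau)>u)$. For the
exponential distribution we have
\begin{equation}\label{eq:hazard}
\rho_q(\tau,u)\le\beta\cdot\pi_q(\tau,u).
\end{equation}

Consider a subset $I\subseteq T$ with $m+1$ elements. Let $Z_I$ be the event that
there is $(\tau,u)\in\Delta\times\IR$ with $E_q=u+f_q(\tau)$ for $q\in I$ and
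$E_q\le u+f_q(\tau)$ for $q\notin I$. The affine map
\[
\IR^m\times\IR\to\IR^I,\qquad(\tau,u)\mapsto\bigl(u+f_q(\tau)\bigr)_{q\in I}
\]
has a determinant of absolute value at most $J$. If the determinant is zero, the
image is a null set and $\IP(Z_I)=0$. Otherwise we use the map as a change of
variables. In both cases
\[
\IP(Z_I)\le J\int_\Delta\int_{\IR}\;\prod_{q\in I}\rho_q
\prod_{q\in T\setminus I}(1-\pi_q)\;du\,d\tau.
\]
Single out one element $q_0\in I$, apply~\eqref{eq:hazard} to the other $m$
elements, and sum over $I$. We obtain
\[
\sum_I\IP(Z_I)\le\beta^mJ\int_\Delta\sum_{q_0\in T}\int_{\IR}\rho_{q_0}
\sum_{\substack{I'\subseteq T\setminus\{q_0\}\\|I'|=m}}\;\prod_{q\in I'}\pi_q
\prod_{q\notin I'\cup\{q_0\}}(1-\pi_q)\;du\,d\tau.
\]
For fixed $\tau$ and $q_0$, the integral over $u$ is the probability that exactly
$m$ of the numbers $g_q(\tau)$ exceed $g_{q_0}(\tau)$. For fixed $\tau$ these
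numbers are almost surely distinct, so this happens for at most one $q_0$. Hence
the sum over $q_0$ is at most $1$, and the lemma follows.
\end{proof}

\subsection{Replacing a complex by its homology}

Let $P_*$ be a based free $\IR Q$-chain complex. The elements $gb$, for $g\in Q$
and $b$ in the $\IR Q$-basis, form an $\IR$-basis. For two such elements write
$y'\prec y$ if there is a sequence $y=y_0,\dots,y_k=y'$ with $k\ge1$ in which
each $y_i$ occurs with non-zero coefficient in $\partial y_{i-1}$. A \emph{based
subcomplex} is a subcomplex generated by a subset of the $\IR Q$-basis.

\begin{lemma}\label{lem:perturbation}
Fix an $\IR Q$-chain complex $K_*$ and put $H_*=H_*(K_*)$. To every based free
$\IR Q$-chain complex $P_*$ one can assign an $\IR Q$-linear differential
$\partial'$ on $P_*\otimes H_*$ and an $\IR Q$-chain homotopy equivalence
\[
\iota'\colon(P_*\otimes H_*,\partial')\to P_*\otimes K_*
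\]
such that:
\begin{enumerate}
\item\label{lem:perturbation:support} For every element $y$ of the $\IR$-basis of
$P_*$ we have $\partial'(y\otimes H_*)\subseteq\sum_{y'\prec y}y'\otimes H_*$;
\item\label{lem:perturbation:natural} The maps $\partial'$ and $\iota'$ are
compatible with inclusions of based subcomplexes.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $K_*$ as a complex of vector spaces. Choose $\IR$-linear chain maps
$\iota\colon H_*\to K_*$ and $p\colon K_*\to H_*$ and a homotopy $h$ with
$p\iota=\id$, $\iota p-\id=\partial h+h\partial$, $h\iota=0$, $ph=0$ and $h^2=0$.
For $\theta\in\{\iota,p,h\}$ put
\[
\widehat\theta(gb\otimes u)=(-1)^{\deg(\theta)\deg(b)}\cdot
gb\otimes g\,\theta(g^{-1}u).
\]
These maps are $\IR Q$-linear. They satisfy the same identities as $\iota,p,h$,
with respect to the differential $\id\otimes\partial$ on $P_*\otimes K_*$ and the
zero differential on $P_*\otimes H_*$.

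Now add $t=\partial\otimes\id$ to the differential of $P_*\otimes K_*$. The map
$t\widehat h$ lowers the degree in $P_*$, so it is locally nilpotent. The
homological perturbation lemma (see for instance~\cite{Cra}) says that
\[
\partial'=\sum_{j\ge0}\widehat p\,(t\widehat h)^j\,t\,\widehat\iota
\qquad\text{and}\qquad
\iota'=\sum_{j\ge0}(\widehat h\,t)^j\,\widehat\iota
\]
are a differential and a chain homotopy equivalence. Both assertions can be read
off from these formulas, because $\widehat\iota$, $\widehat p$ and $\widehat h$
do not change the first tensor factor $gb$.
\end{proof}

\section{Proof of Theorem~\ref{the:main}}

\begin{remark}[Strategy]
We compare a resolution $P_*$ of $\IR$ over $\IR Q$ with $\Lambda_*$ by way of
the bar resolution. In Subsection~\ref{subsec:short} we construct, for large $m$,
a map $B_*\to\Lambda_*$ which kills all $a$-short $m$-simplices. This works for
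every finitely generated group. In Subsection~\ref{subsec:linear} we use the
finite-dimensionality of the homology to construct a resolution $P_*$ and a map
$P_*\to B_*$ whose image involves only $a$-short simplices. The composite is a
chain homotopy equivalence which is zero in degree $m$.
\end{remark}

\subsection{Short simplices carry no homology}\label{subsec:short}

\begin{proposition}\label{pro:short}
Let $Q$ be a finitely generated group and let $a\ge1$ be an integer. For every
sufficiently large $m$ there is an augmentation preserving $\IR Q$-chain map
$\varphi_*\colon B_*\to\Lambda_*$ with $\varphi_m(\sigma)=0$ for all $a$-short
$m$-simplices $\sigma$.
\end{proposition}
\begin{proof}
Let $\Prob(Q)\subseteq\IR Q$ be the convex set of finitely supported probability
measures on $Q$. For $q\in Q$, $\mu\in\Prob(Q)$ and $E\in\Omega=[0,\infty)^Q$ put
\[
f_q(\mu)=\sum_{x\in Q}\mu(x)\cdot d(q,x),\qquad g^E_q(\mu)=E_q-f_q(\mu).
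\]
We will send a point $\mu$ to the elements $q$ maximizing $g_q^E(\mu)$, for a
suitable random $E$.

\smallskip\noindent
\emph{Step 1: Coordinates.} Put
$\Delta=\{\tau\in\IR^m\mid1\ge\tau_1\ge\dots\ge\tau_m\ge0\}$, so that
$\vol(\Delta)=1/m!$. An $m$-simplex $\sigma=(x_0,\dots,x_m)$ defines an affine map
\[
\sigma\colon\Delta\to\Prob(Q),\qquad
\tau\mapsto x_0+\sum_{i=1}^m\tau_i\cdot(x_i-x_{i-1}),
\]
which sends the vertices of $\Delta$ to $x_0,\dots,x_m$. With
$\ell_i=d(x_{i-1},x_i)$ we have for all $q\in Q$
\begin{equation}\label{eq:gradient}
\left|\frac{\partial(f_q\circ\sigma)}{\partial\tau_i}\right|
=\bigl|d(q,x_i)-d(q,x_{i-1})\bigr|\le\ell_i.
\end{equation}
Suppose that $\sigma$ is $a$-short and let $q_0,\dots,q_m\in Q$. Consider the
$(m,m)$-matrix of the partial derivatives of the functions
$(f_{q_j}-f_{q_0})\circ\sigma$ for $j=1,\dots,m$. The vector of derivatives with
respect to $\tau_i$ has Euclidean norm at most $2\ell_i\sqrt m$. By Hadamard's
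inequality and the inequality between the geometric and the arithmetic mean, the
determinant has absolute value at most
\begin{equation}\label{eq:Hadamard}
\prod_{i=1}^m2\ell_i\sqrt m\;\le\;(2a\sqrt m)^m.
\end{equation}

\smallskip\noindent
\emph{Step 2: An invariant measure.} Put $R=(2a+1)m+1$ and let $T$ be the ball of
radius $R$ around $1$. For $\eta\in[0,1]$ let $Z(\eta)\subseteq\Omega$ be the set
of those $E$ which satisfy at least one of the following conditions:
\begin{enumerate}[(a)]
\item $E_1>m$;
\item There are an $a$-short $m$-simplex $\sigma$ with $x_0=1$, a point
$\mu\in\sigma(\Delta)$, and $m+1$ distinct elements $q\in T$ with
$g_q^E(\mu)\ge\max_{q'\in T}g^E_{q'}(\mu)-\eta$.
\end{enumerate}
This is a Borel set determined by the coordinates in $T$. By compactness of
$\Delta$ and finiteness of the other choices in (b), the sets $Z(\eta)$ decrease
to $Z(0)$ as $\eta$ decreases to $0$.

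Fix $\beta$, independent of $m$, with $e^\beta>s^{4a+2}$. Let $\IP$ be the product
of exponential distributions with parameter $\beta$. Lemma~\ref{lem:ties}
together with~\eqref{eq:count} and~\eqref{eq:Hadamard} gives
\[
\IP(Z(0))\le e^{-\beta m}+(2^{a+1}s^a)^m\cdot\frac{(2a\beta\sqrt m)^m}{m!}.
\]
Put $D=s^{2R}=s^{(4a+2)m+2}$. At most $D$ elements $g$ satisfy
$gT\cap T\neq\emptyset$. We have $D\cdot e^{-\beta m}\to0$ for $m\to\infty$ by
the choice of $\beta$. Moreover $m^{m/2}/m!\le(e/\sqrt m)^m$ decays faster than
any exponential function of $m$. Hence $e\cdot D\cdot\IP(Z(0))<1$ for all
sufficiently large $m$.

Fix such an $m$ and choose $\eta\in(0,1]$ with $e\cdot D\cdot\IP(Z(\eta))\le1$.
By Lemma~\ref{lem:LLL} there is a $Q$-invariant probability measure $\nu$ which
is concentrated on
\[
\Omega'=\Omega\setminus\bigcup_{x\in Q}xZ(\eta)\;\subseteq\;[0,m]^Q.
\]

Let $E\in\Omega'$, let $\sigma=(x_0,\dots,x_m)$ be $a$-short, and let
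$\mu\in\sigma(\Delta)$. We claim that
\begin{equation}\label{eq:few}
\bigl|\{q\in Q\mid g_q^E(\mu)\ge g^E_{q'}(\mu)-\eta
\text{ for all }q'\in Q\}\bigr|\le m.
\end{equation}
Indeed, the support of $\mu$ lies within distance $am$ of $x_0$. Hence
$g^E_{x_0}(\mu)\ge-am$ and $g_q^E(\mu)\le m+am-d(q,x_0)$. So every $q$ counted
in~\eqref{eq:few} satisfies $d(q,x_0)\le R$, that is, $q\in x_0T$. The claim
follows because $E\notin x_0Z(\eta)$.

\smallskip\noindent
\emph{Step 3: The chain map.} Let $E\in\Omega'$ and $\mu\in\Prob(Q)$. Since $f_q(\mu)$
is a proper function of $q$ and $0\le E_q\le m$, the function
$q\mapsto g_q^E(\mu)$ attains its maximum. All maximizers lie in a finite set
which depends on $\mu$ but not on $E$. Let $\psi_E(\mu)\in\IR Q$ be the average
of the maximizers. It depends measurably on $E$ and satisfies
$\varepsilon(\psi_E(\mu))=1$ and $\psi_{gE}(g\mu)=g\psi_E(\mu)$.

Let $L_*$ be the complex of affine chains in $\Prob(Q)$, so that $L_j$ has the
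tuples $(\mu_0,\dots,\mu_j)$ as $\IR$-basis. It contains $B_*$. As
$\varepsilon(\psi_E(\mu))=1$, the formula
\[
\Psi_E(\mu_0,\dots,\mu_j)=\psi_E(\mu_0)\wedge\dots\wedge\psi_E(\mu_j)
\]
defines an augmentation preserving $\IR$-linear chain map
$\Psi_E\colon L_*\to\Lambda_*$.

Barycentric subdivision $\sd\colon L_*\to L_*$ is an $\IR Q$-chain map which is
the identity in degree $0$. Choose $k$ so large that the simplices of the $k$th
barycentric subdivision of $\Delta$ have diameter at most $\eta/(2am)$ in the
maximum norm. Define for any simplex $\sigma$ of $B_*$
\[
\varphi_*(\sigma)=\int_{\Omega'}\Psi_E(\sd^k\sigma)\,d\nu(E).
\]
For fixed $\sigma$ the integrand is measurable and takes finitely many values, so
the integral exists. The map $\varphi_*$ is an augmentation preserving chain map.
It is $\IR Q$-linear because $\nu$ is $Q$-invariant.

\smallskip\noindent
\emph{Step 4: Vanishing.} Let $\sigma$ be an $a$-short $m$-simplex, let
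$(\mu_0,\dots,\mu_m)$ occur in $\sd^k\sigma$, and let $E\in\Omega'$.
By~\eqref{eq:gradient} and the choice of $k$ we have
$|f_q(\mu_i)-f_q(\mu_0)|\le\eta/2$ for all $q$ and $i$. If $q$ is a maximizer at
$\mu_i$, then for all $q'\in Q$
\[
g^E_q(\mu_0)\ge g^E_q(\mu_i)-\eta/2\ge g^E_{q'}(\mu_i)-\eta/2
\ge g^E_{q'}(\mu_0)-\eta.
\]
By~\eqref{eq:few} applied to $\mu_0$, the $m+1$ vectors
$\psi_E(\mu_0),\dots,\psi_E(\mu_m)$ lie in a subspace of dimension at most $m$.
Their exterior product is therefore zero. Hence $\varphi_m(\sigma)=0$, which
proves Proposition~\ref{pro:short}.
\end{proof}

\begin{remark}\label{rem:credits}
Partitions defined by distance functions with exponentially distributed shifts
are due to Miller, Peng and Xu~\cite{MPX}. The principle that a cycle of small
volume is homologically negligible goes back to Gromov~\cite{Gro}. It has been
developed in terms of Urysohn width by Papasoglu~\cite{Pap}, and in an
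equivariant form, with invariant measures, by Braun and Sauer~\cite{BS}. To our
recollection, a closely related vanishing theorem for ``sparse'' cycles of high
degree, proved with separating filtrations, underlies a 2026 preprint of OpenAI
on the Bass trace conjecture. We have not been able to consult that preprint and
use nothing from it, but we claim no priority for the principle expressed by
Proposition~\ref{pro:short}.
\end{remark}

\subsection{A resolution with linear weights}\label{subsec:linear}

The construction in this subsection is in the tradition of the twisted
resolutions of Wall~\cite{Wal} and Eisenbud~\cite{Eis}. The point is to keep
track of word lengths.

\begin{definition}[Weight]
A \emph{weight} on a based free $\IR Q$-chain complex is a function $w$ from its
$\IR Q$-basis to $\IN$ such that
\begin{equation}\label{eq:weight}
|g|+w(b')\le w(b)
\end{equation}
whenever $gb'$ occurs with non-zero coefficient in $\partial b$.
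\end{definition}

By the triangle inequality, \eqref{eq:weight} then holds whenever $gb'\prec b$.

\begin{proposition}\label{pro:linear}
Let $Q$ be finitely generated. Let $C_*$ be a finite based free $\IR Q$-chain
complex such that $H_0(C_*)$ is the trivial module $\IR$ and $H_*(C_*)$ is
finite-dimensional. Then there are a based free $\IR Q$-resolution $P_*$ of
$\IR$, a weight $w$ on $P_*$, and an integer $a\ge1$ such that
$w(b)\le a\cdot\deg(b)$ for all basis elements $b$.
\end{proposition}
\begin{proof}
Let $\varepsilon\colon C_*\to\IR$ be the augmentation given by $H_0(C_*)=\IR$.
Let $K_*$ be its kernel and put $H_*=H_*(K_*)$. Then $H_*$ is finite-dimensional
and $H_0=0$. Fix a homogeneous $\IR$-basis of $H_*$. Let $N$ be an integer with
$C_j=0$ for $j>N$.

\smallskip\noindent
\emph{Construction.} Let $P_*$ be any based free $\IR Q$-chain complex with a
chain map $\varepsilon\colon P_*\to\IR$. Using Lemma~\ref{lem:perturbation} define
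\[
\alpha\colon(P_*\otimes H_*,\partial')\xrightarrow{\;\iota'\;}P_*\otimes K_*
\xrightarrow{\;\varepsilon\otimes\id\;}K_*\subseteq C_*.
\]
Let $F(P_*)$ be the mapping cone of $\alpha$. Explicitly,
\[
F(P_*)_j=C_j\oplus(P_*\otimes H_*)_{j-1},\qquad
\partial(c,y)=(\partial c+\alpha(y),-\partial'y).
\]
This is again a based free complex. Its basis consists of the basis elements $c$
of $C_*$ and the elements $[b|v]=(0,b\otimes v)$, for basis elements $b$ of $P_*$
and $v$ of $H_*$. Note that
\begin{equation}\label{eq:degree}
\deg([b|v])=\deg(b)+\deg(v)+1\ge\deg(b)+2.
\end{equation}
Since $\alpha$ takes values in $K_*$, we get an augmentation of $F(P_*)$ by
$(c,y)\mapsto\varepsilon(c)$.

By Lemma~\ref{lem:perturbation}~\eqref{lem:perturbation:natural}, the operation
$F$ preserves inclusions of based subcomplexes compatible with the augmentations.
Starting from the zero complex, we obtain an ascending sequence
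$0\subseteq F(0)\subseteq F(F(0))\subseteq\cdots$. From now on $P_*$ denotes its
union. Then
\[
P_*=F(P_*).
\]
By~\eqref{eq:degree}, each $P_j$ has finite rank.

\smallskip\noindent
\emph{Exactness.} Put $J_*=\cone(\varepsilon\colon P_*\to\IR)$. The augmentation
of $P_*=F(P_*)$ is the composite
\[
\cone(\alpha)\longrightarrow\cone(P_*\otimes K_*\to C_*)\longrightarrow
\cone(K_*\to C_*)\longrightarrow\IR.
\]
The first and the last map are homology isomorphisms. The middle map is induced
by $\varepsilon\otimes\id\colon P_*\otimes K_*\to K_*$ and the identity of $C_*$,
so its cone has the homology of the suspension of $J_*\otimes K_*$. The K\"unneth
formula gives
\[
H_j(J_*)\cong\bigoplus_{i\ge1}H_{j-1-i}(J_*)\otimes H_i.
\]
Induction on $j$ shows $H_j(J_*)=0$ for all $j$. So $P_*$ is a resolution of
$\IR$.

\smallskip\noindent
\emph{The weight.} The map $\alpha$ vanishes in degrees above $N$, so it is
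non-zero on only finitely many basis elements $b\otimes v$. Hence there is an
integer $\lambda\ge1$ such that $|g|\le\lambda$ whenever some $gc'$ occurs in an
element $\partial c$ or $\alpha(b\otimes v)$, where $c,c',b,v$ are basis
elements. Put $a=\lambda(N+1)$ and define recursively
\[
w(c)=\lambda\cdot\deg(c),\qquad w([b|v])=w(b)+a.
\]
Then $w(b)\le a\cdot\deg(b)$ for all basis elements $b$ by~\eqref{eq:degree}.

We check~\eqref{eq:weight} by induction on the degree. It is clear for the basis
elements of $C_*$. The boundary of $[b|v]$ has two kinds of terms. A term $gc'$
coming from $\alpha$ satisfies
\[
|g|+w(c')\le\lambda+\lambda N=a\le w([b|v]).
\]
A term coming from $\partial'$ lies in $gb'\otimes H_*$ for some $gb'\prec b$, by
Lemma~\ref{lem:perturbation}~\eqref{lem:perturbation:support}. It is therefore a
linear combination of elements $g\cdot[b'|v']$. The induction hypothesis applies
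in all degrees up to $\deg(b)$ and yields
\[
|g|+w([b'|v'])=|g|+w(b')+a\le w(b)+a=w([b|v]).
\]
This proves Proposition~\ref{pro:linear}.
\end{proof}

\begin{lemma}\label{lem:coning}
Let $P_*$ be a based free $\IR Q$-resolution of $\IR$ with a weight $w$. Then
there is an augmentation preserving $\IR Q$-chain map $\theta_*\colon P_*\to B_*$
such that, for each basis element $b$, the chain $\theta_*(b)$ is a linear
combination of simplices with first vertex $1$ and length at most $w(b)$.
\end{lemma}
\begin{proof}
Let $\kappa(x_0,\dots,x_j)=(1,x_0,\dots,x_j)$ be the usual $\IR$-linear
contraction of the augmented bar resolution. For a basis element $b$ put
$\theta_0(b)=\varepsilon(b)\cdot(1)$ if $\deg(b)=0$, and
$\theta_j(b)=\kappa(\theta_{j-1}(\partial b))$ if $\deg(b)=j\ge1$. Extended
$\IR Q$-linearly, this is an augmentation preserving chain map. Suppose that
$gb'$ occurs in $\partial b$. By induction, the simplices of $\theta_{j-1}(gb')$
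have first vertex $g$ and length at most $w(b')$. Their images under $\kappa$
have first vertex $1$ and length at most $|g|+w(b')\le w(b)$.
\end{proof}

\subsection{The chain complex version}

\begin{proposition}\label{pro:chain}
Let $Q$ be a group and let $C_*$ be an $\IR Q$-chain complex of finite length
consisting of finitely generated projective modules. Suppose that $H_0(C_*)$ is
the trivial module $\IR$ and that $H_*(C_*)$ is finite-dimensional with top
degree $r$. Then:
\begin{enumerate}
\item\label{pro:chain:finite} The dimension $\delta=\cd_{\IR}(Q)$ is finite;
\item\label{pro:chain:corner} There is an $\IR Q$-module $W$ with
$H^{\delta+r}\bigl(\hom_{\IR Q}(C_*,W)\bigr)\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\eqref{pro:chain:finite} The trivial module $\IR$ is finitely presented, so $Q$
is finitely generated.

We first reduce to free modules. Choose finitely generated projective modules
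$C_j'$, almost all zero, such that each $C_j\oplus C_j'$ is free. Form the direct
sum of $C_*$, its suspension, and the complexes $\id\colon C_j'\to C_j'$ placed in
degrees $j+1$ and $j$. In degree $j$ it is the free module
$(C_j\oplus C_j')\oplus(C_{j-1}\oplus C'_{j-1})$. Its homology is
finite-dimensional and equals $\IR$ in degree $0$. So
Proposition~\ref{pro:linear} applies to this complex.

Together with Lemma~\ref{lem:coning} we obtain a free resolution $P_*$ of $\IR$,
an integer $a$, and an augmentation preserving $\IR Q$-chain map
$\theta_*\colon P_*\to B_*$ such that, for every $m$, the image of $\theta_m$
lies in the span of the $a$-short $m$-simplices. Choose $m$ and $\varphi_*$ as in
Proposition~\ref{pro:short}. The composite
\[
\varphi_*\circ\theta_*\colon P_*\to\Lambda_*
\]
is an augmentation preserving map of projective resolutions of $\IR$, and hence
an $\IR Q$-chain homotopy equivalence. It is zero in degree $m$. Therefore
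$H^m(Q;V)=0$ for every $\IR Q$-module $V$, which means $\cd_{\IR}(Q)<m$.

\smallskip\noindent
\eqref{pro:chain:corner} Choose an $\IR Q$-module $V$ with $H^\delta(Q;V)\neq0$
and put $W=H_r(C_*)\otimes V$. The spectral sequence
\[
E_2^{p,q}=H^p\bigl(Q;\hom_{\IR}(H_q(C_*),W)\bigr)\;\Longrightarrow\;
H^{p+q}\bigl(\hom_{\IR Q}(C_*,W)\bigr)
\]
vanishes for $p>\delta$ and for $q>r$. So its abutment in degree $\delta+r$ is
\[
E_2^{\delta,r}=H^\delta\bigl(Q;\operatorname{End}_{\IR}(H_r(C_*))\otimes V\bigr).
\]
As $H_r(C_*)$ is finite-dimensional and non-zero, the identity and the trace
exhibit the trivial module as a direct summand of
$\operatorname{End}_{\IR}(H_r(C_*))$. Hence $E_2^{\delta,r}$ contains
$H^\delta(Q;V)\ne0$.
\end{proof}

\subsection{Completion of the proofs}\label{subsec:finish}

\begin{proof}[Proof of Theorem~\ref{the:main}]
\eqref{the:main:cd} Apply Proposition~\ref{pro:chain} to the cellular chain
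complex $C_*(\overline{X};\IR)$. We obtain $H^{\delta+r}(X;W)\ne0$ for some $W$,
where $\delta=\cd_{\IQ}(Q)$. Hence $\delta+r\le n$.

\smallskip\noindent
\eqref{the:main:norm} Gromov's Mapping Theorem~\cite[Section~3.1]{Gro} says that a
map of connected countable $CW$-complexes preserves the $\ell^1$-seminorm on real
homology if it induces on fundamental groups an epimorphism with amenable kernel.
This applies to the classifying map $X\to BQ$ of the covering. By
assertion~\eqref{the:main:cd} we have $H_j(BQ;\IR)=0$ for $j>n-r$, and the claim
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:groups}]
\eqref{the:groups:ineq} Let $F_*$ be a resolution of $\IQ$ of finite length by
finitely generated projective $\IQ G$-modules, and put
$C_*=\IR Q\otimes_{\IQ G}F_*$. Then $H_*(C_*)=H_*(N;\IR)$, and the cohomology of
$\hom_{\IR Q}(C_*,W)$ is $H^*(G;W)$. Proposition~\ref{pro:chain} gives
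$\cd_{\IQ}(Q)+r\le\cd_{\IQ}(G)$.

\smallskip\noindent
\eqref{the:groups:eq} If $N$ is of type FP over $\IQ$, then $H_*(N;\IQ)$ is
finite-dimensional. So $\cd_{\IQ}(Q)<\infty$ by
assertion~\eqref{the:groups:ineq}. Over a field, the dimension is additive in
every extension whose kernel is of type FP and whose quotient has finite
dimension, by Fel'dman's theorem~\cite[Theorem~5.5]{Bie}. This gives the stated
equality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} A.~Bernshteyn, \emph{Measurable versions of the Lov\'asz Local
Lemma}, Adv. Math. \textbf{353} (2019), 153--223.

\bibitem{Bie} R.~Bieri, \emph{Homological dimension of discrete groups}, second
edition, Queen Mary College Mathematical Notes, London, 1981.

\bibitem{BS} S.~Braun and R.~Sauer, \emph{Volume and macroscopic scalar
curvature}, Geom. Funct. Anal. \textbf{31} (2021), 1321--1376.

\bibitem{Bro} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in
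Mathematics 87, Springer, 1982.

\bibitem{Bur} D.~Burghelea, \emph{The cyclic homology of the group rings},
Comment. Math. Helv. \textbf{60} (1985), 354--365.

\bibitem{CWY} S.~Cappell, S.~Weinberger and M.~Yan, \emph{Closed aspherical
manifolds with center}, J. Topol. \textbf{6} (2013), 1009--1018.

\bibitem{CG} J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group
cohomology}, Topology \textbf{25} (1986), 189--215.

\bibitem{Cra} M.~Crainic, \emph{On the perturbation lemma, and deformations},
arXiv:math/0403266.

\bibitem{Eis} D.~Eisenbud, \emph{Homological algebra on a complete intersection,
with an application to group representations}, Trans. Amer. Math. Soc.
\textbf{260} (1980), 35--64.

\bibitem{EM} A.~Engel and M.~Marcinkowski, \emph{Burghelea conjecture and
asymptotic dimension of groups}, J. Topol. Anal. \textbf{12} (2020), 321--356.

\bibitem{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst.
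Hautes \'Etudes Sci. \textbf{56} (1982), 5--99.

\bibitem{HL} J.~A.~Hillman and P.~A.~Linnell, \emph{Elementary amenable groups of
finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math.
Soc. Ser. A \textbf{52} (1992), 237--241.

\bibitem{LMR} C.~L\"oh, M.~Moraschini and G.~Raptis, \emph{On the simplicial
volume and the Euler characteristic of (aspherical) manifolds}, Res. Math. Sci.
\textbf{9} (2022), Paper No.~44.

\bibitem{Lue02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to
geometry and $K$-theory}, Ergebnisse der Mathematik und ihrer Grenzgebiete 44,
Springer, 2002.

\bibitem{Lue13} W.~L\"uck, \emph{Approximating $L^2$-invariants and homology
growth}, Geom. Funct. Anal. \textbf{23} (2013), 622--663.

\bibitem{MPX} G.~L.~Miller, R.~Peng and S.~C.~Xu, \emph{Parallel graph
decompositions using random shifts}, Proceedings of the 25th ACM Symposium on
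Parallelism in Algorithms and Architectures (2013), 196--203.

\bibitem{MT} R.~A.~Moser and G.~Tardos, \emph{A constructive proof of the general
Lov\'asz Local Lemma}, J. ACM \textbf{57} (2010), Article~11.

\bibitem{Pap} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal.
\textbf{30} (2020), 574--587.

\bibitem{Wal} C.~T.~C.~Wall, \emph{Resolutions for extensions of groups}, Proc.
Cambridge Philos. Soc. \textbf{57} (1961), 251--255.

\bibitem{Weg} C.~Wegner, \emph{$L^2$-invariants of finite aspherical
$CW$-complexes}, Manuscripta Math. \textbf{128} (2009), 469--481.

\bibitem{Wes} J.~E.~West, \emph{Mapping Hilbert cube manifolds to ANR's: a
solution of a conjecture of Borsuk}, Ann. of Math. (2) \textbf{106} (1977), 1--18.

\bibitem{Yan} K.~Yano, \emph{Gromov invariant and $S^1$-actions}, J. Fac. Sci.
Univ. Tokyo Sect. IA Math. \textbf{29} (1982), 493--501.

\end{thebibliography}

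\end{document}
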